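\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,cite}
\usepackage[a4paper,margin=30mm]{geometry}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Pd}{\mathsf{P}}
\newcommand{\Ed}{\mathsf{E}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{assum}{Assumption}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]

\title{The onset of disorder relevance in renewal models\\ of statistical mechanics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how quenched disorder moves the critical point of the constrained pinning model, which underlies the Poland-Scheraga model of DNA denaturation and the wetting of an inhomogeneous wall. The waiting times have a regularly varying tail of index $-\kappa$ with $\kappa\in(0,1)$. In the marginal case $\kappa=1/2$, which is the case of two-dimensional wetting, the shift of the critical point was known only on a logarithmic scale. We determine its exact asymptotics: the pure free energy at the quenched critical point, divided by the growth rate of the second moment of the partition function, converges to a universal positive constant. The quenched free energy has a universal scaling form in the same regime. These results also hold for a class of models with $\kappa$ slightly smaller than $1/2$. There, disorder becomes relevant at an explicit positive strength, the critical curve departs from the annealed one with exponent $\kappa/(1-2\kappa)$, and the threshold is described by a random scale-invariant limit. Finally, for every $\kappa\in(0,1)$ and every disorder strength we prove that the quenched and pure free energies are comparable outside a window proportional to the shift. In particular, disorder that does not move the critical point cannot change the critical exponent.\\

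\noindent Keywords: Renewal processes; Polymer pinning models; Quenched disorder; Harris criterion; Critical point shift; Universality\\

\noindent Mathematics Subject Classification 2020: Primary 60K35; 82B44, Secondary 60K05; 60K37; 82B27
\end{abstract}

\section{Introduction}
\label{sec:intro}

The Poland-Scheraga model of DNA denaturation and several lattice models of fluids, proteins, and epitaxy are instances of one object, the constrained pinning model \cite{ZamStat}. When this model is homogeneous its critical point is explicit, and at that point the Gibbs measure is the law of a conditioned renewal process. Zamparo \cite{Zam} has used this fact to obtain the sharp asymptotics of the critical fluctuations at a discontinuous transition. Actual DNA strands and substrates are not homogeneous, and the standard remedy is to attach a quenched random charge to each site \cite{GBook,GSF}. The transition is then continuous for every tail index \cite{GTsmooth}, and the model is no longer solvable. Two questions come before any other: where is the critical point, and how close to it does the homogeneous description remain valid?

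The Harris criterion \cite{Harris} predicts that weak disorder is irrelevant if the tail index $\kappa$ of the waiting times is smaller than $1/2$, and relevant if it is larger. It is silent about $\kappa=1/2$, which is the value for the simple random walk and hence for wetting in two dimensions. This case was disputed for a long time. Forgacs, Luck, Nieuwenhuizen, and Orland \cite{FLNO} found no shift of the critical point. Derrida, Hakim, and Vannimenus \cite{DHV} predicted an exponentially small shift, set by the length at which the second moment of the partition function blows up. Giacomin, Lacoin, and Toninelli \cite{GLT1,GLT2} proved that there is a shift, and Berger and Lacoin \cite{BL} identified the leading order of its logarithm. Exact and universal asymptotics of the shift are available for $\kappa>1$ \cite{BCPSZ} and for $1/2<\kappa<1$ \cite{CTT}. To the best of our knowledge, for $\kappa=1/2$ even its order of magnitude was not known. For $\kappa<1/2$ strong disorder can shift the critical point \cite{Tbeyond}, but the passage from irrelevance to relevance has not been described.

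This paper determines the exact asymptotics of the critical curve in the marginal case and proves that they are universal. It does the same at the threshold of relevance for a class of models with $\kappa$ slightly below $1/2$. It also answers the second question above for all $\kappa\in(0,1)$ and all disorder strengths. The rest of this section defines the model and recalls what is known. Section \ref{sec:results} states the results and applies them to wetting. Section \ref{sec:proof} contains the proofs, except for three moment computations that are placed in the appendices.

\subsection{Disordered pinning models}

Let $S_1,S_2,\ldots$ be independent \textit{waiting times} with common distribution $p$ on $\{1,2,\ldots\}$ under a law $\PP$. Let $U_t$ be the indicator that $t$ is one of the renewal times $0,S_1,S_1+S_2,\ldots$, and set
\begin{equation*}
N_t:=\sum_{i=1}^tU_i,\qquad u(t):=\EE[U_t],\qquad \Q(x):=\PP[S_1>x].
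\end{equation*}
\begin{assum}
\label{ass1}
There exist $\kappa\in(0,1)$ and a slowly varying function $\mathcal{L}$ such that $p(s)=\mathcal{L}(s)s^{-\kappa-1}>0$ for all $s\ge1$.
\end{assum}
The \textit{charges} $\{\omega_i\}_{i\in\mathbb{Z}}$ have law $\Pd$, with expectation $\Ed$, and are independent of the waiting times.
\begin{assum}
\label{ass2}
The charges are independent and identically distributed with mean $0$ and variance $1$, and $\lambda(\beta):=\ln\Ed[e^{\beta\omega_0}]$ is finite for all real $\beta$.
\end{assum}
Both assumptions are in force throughout. Given a disorder strength $\beta\ge0$ and a binding energy $h\in\mathbb{R}$, a renewal at $i$ receives the weight $\xi_i:=e^{\beta\omega_i-\lambda(\beta)+h}$. The \textit{constrained partition function} and the \textit{quenched free energy} are
\begin{equation*}
Z_t^c:=\EE\bigg[U_t\prod_{i=1}^t\xi_i^{U_i}\bigg],\qquad F(\beta,h):=\lim_{t\uparrow\infty}\frac1t\ln Z_t^c.
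\end{equation*}
The limit exists almost surely and in mean and is not random (see \cite{GBook}, chapter 4). It is convex and non-decreasing in $h$, and its derivative in $h$ is the asymptotic density $N_t/t$ of renewals under the Gibbs measure. The \textit{pure free energy} $F_o(h):=F(0,h)$ vanishes for $h\le0$ and solves $\sum_{s\ge1}p(s)e^{h-F_o(h)s}=1$ for $h>0$. It coincides with the annealed free energy, so that $0\le F(\beta,h)\le F_o(h)$. Therefore the \textit{critical point}
\begin{equation*}
h_c(\beta):=\max\big\{h\in\mathbb{R}:F(\beta,h)=0\big\}
\end{equation*}
is non-negative and equals the shift caused by disorder. It is non-decreasing in $\beta$ (see \cite{GLT2}, proposition 6.1).

\subsection{The second moment and disorder relevance}

The variance of $\xi_0$ at $h=0$ is $\sigma^2(\beta):=e^{\lambda(2\beta)-2\lambda(\beta)}-1$, which has a positive derivative for $\beta>0$. The \textit{second moment threshold} is
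\begin{equation*}
\beta_2:=\inf\Big\{\beta>0:\sigma^2(\beta)\sum_{t\ge1}u(t)^2>1\Big\}.
\end{equation*}
For $\beta>\beta_2$ and $h=0$ the second moment $\Ed[(Z_t^c)^2]$ grows exponentially in $t$. Its rate $F_2(\beta)>0$ is defined by
\begin{equation}
\label{defF2}
\sigma^2(\beta)\sum_{t\ge1}u(t)^2e^{-F_2(\beta)t}=1,
\end{equation}
and it goes to zero as $\beta\downarrow\beta_2$. One has $\beta_2>0$ if $\kappa<1/2$ and $\beta_2=0$ if $\kappa>1/2$.

For $\beta<\beta_2$ it is known that $h_c(\beta)=0$ and that $F(\beta,\cdot)$ has the pure critical exponent $1/\kappa$ \cite{Alex,Treplica,Lmart}. More generally, these conclusions hold if the partition function without the constraint $U_t=1$ is uniformly integrable at $h=0$ \cite{Lmart}. If $\beta_2=0$, then $h_c(\beta)>0$ for all $\beta>0$ \cite{DGLT,AZ,GLT1,GLT2,BL}. For $1/2<\kappa<1$, the theorem of Caravenna, Toninelli, and Torri \cite{CTT} can be rephrased by saying that $F_o(h_c(\beta))/F_2(\beta)$ has a positive finite limit as $\beta\downarrow0$, and that the limit depends only on $\kappa$. Its proof rests on a continuum model built from Wiener chaos, a construction that fails for $\kappa\le1/2$.

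\section{Main results}
\label{sec:results}

\subsection{The critical curve}

We consider the following two situations.
\begin{assum}
\label{ass3}
One of these conditions holds:
\begin{enumerate}[{\upshape(i)}]
\item $\kappa=1/2$ and $\sum_{t\ge1}u(t)^2=+\infty$;
\item $K^{-1}\le t^{1-\kappa}u(t)\le K$ for some $K$ and all $t\ge1$, and $\kappa_o<\kappa<1/2$.
\end{enumerate}
Here $\kappa_o\in[9/20,1/2)$ is a number, fixed in appendix \ref{app:third}, that depends only on $K$ and on the law of the charges.
\end{assum}
Case (i) comprises all marginal models for which weak disorder shifts the critical point, and it has $\beta_2=0$. In case (ii) we have $0<\beta_2<+\infty$. Examples are given in section \ref{sec:wetting}. Our main result is the next theorem.

\begin{theorem}
\label{th:main}
Suppose that assumption \ref{ass3} holds. There exist a number $x_\kappa\in(0,+\infty)$ and a function $\Phi_\kappa$ on $[0,+\infty)$, both depending only on $\kappa$, such that
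\begin{enumerate}[{\upshape(a)}]
\item $\displaystyle\lim_{\beta\downarrow\beta_2}\frac{F_o(h_c(\beta))}{F_2(\beta)}=x_\kappa$;
\item $F(\beta,h)/F_2(\beta)\to\Phi_\kappa(x)$ whenever $\beta\downarrow\beta_2$, $h\ge0$, and $F_o(h)/F_2(\beta)\to x$;
\item $\Phi_\kappa(x)=0$ if and only if $x\le x_\kappa$.
\end{enumerate}
\end{theorem}

The functions $F_o$ and $F_2$ are explicit. Hence part (a) gives an asymptotic equivalent of $h_c(\beta)$ in terms of a single constant, which is the same for all functions $\mathcal{L}$ and all laws of the charges. We do not have a closed formula for this constant. Part (a) confirms the prediction of Ref.\ \cite{DHV} in a sharp form: the transition occurs when the pure correlation length $1/F_o$ is a fixed multiple of the length $1/F_2$. A related marginal problem is the directed polymer in two dimensions, whose free energy has recently been determined up to multiplicative constants \cite{BCT,BN}.

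\subsection{A comparison theorem and a scaling limit}

Theorem \ref{th:main} rests on two results of independent interest. The first one needs neither assumption \ref{ass3} nor any smallness of the disorder.

\begin{theorem}
\label{th:comp}
For each $\epsilon>0$ there exists $c>0$, depending only on $\epsilon$ and $p$, such that for every law of the charges and every $\beta\ge0$
\begin{equation*}
c\,F_o(h)\le F(\beta,h)\le F_o(h)\qquad\mbox{if }(1+\epsilon)h_c(\beta)\le h\le1.
\end{equation*}
\end{theorem}

If $h_c(\beta)=0$, then the two free energies are comparable all the way down to the critical point, and by convexity so are the densities of renewals. Thus, at any disorder strength, equality of the quenched and annealed critical points implies equality of the critical exponents. The uniformity of $c$ is what allows us to deduce part (a) of theorem \ref{th:main} from part (b), since convergence of free energies does not by itself imply convergence of critical points.

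The second result concerns partition functions. For a non-empty finite set of integers $\Lambda=\{t_0<\cdots<t_k\}$ put $w(\Lambda):=\prod_{i=1}^kp(t_i-t_{i-1})$ and $\xi_\Lambda:=\prod_{t\in\Lambda}\xi_t$. For $a\le b$ put
\begin{equation*}
Z_{a,b}:=\sum_{\Lambda\,:\,\min\Lambda=a,\ \max\Lambda=b}w(\Lambda)\,\xi_\Lambda,
\end{equation*}
so that $Z_{0,t}=\xi_0Z_t^c$. Non-integer arguments of $p$ and $u$ are rounded up. We call a sequence $(\beta_n,h_n,L_n)$ \textit{admissible with parameters} $x,\tau\in[0,+\infty)$ if $0<\beta_n\to\beta_2$, $h_n\ge0$, $L_n\to+\infty$, and
\begin{equation}
\label{adm}
L_nF_o(h_n)\to x,\qquad 0\le\frac{\sigma^{-2}(\beta_n)-\sum_{t\ge1}u(t)^2e^{-t/L_n}}{L_nu(L_n)^2}\to\tau.
\end{equation}
With $Z_{a,b}$ evaluated at $(\beta_n,h_n)$, we introduce the random measure
\begin{equation*}
\nu_n:=p(L_n)\sum_{1\le a\le b}Z_{a,b}\,\delta_{(a/L_n,\,b/L_n)}.
\end{equation*}

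\begin{theorem}
\label{th:limit}
Suppose that assumption \ref{ass3} holds. Along an admissible sequence, $\nu_n$ converges in law for the vague topology to a random measure $\nu$. This measure is not deterministic and its law depends only on $\kappa$, $x$, and $\tau$.
\end{theorem}

For $\kappa=1/2$, a limit of this kind was constructed by Wei and Yu \cite{WY} for pinning models generated by random walks, following the construction of the critical stochastic heat flow \cite{CSZ}. Theorem \ref{th:limit} allows any slowly varying function in case (i) and does not rely on these works. For $\kappa<1/2$ it has the following consequence. Keep $\beta=\beta_2$ and $h=0$ fixed. Then every sequence $L_n\to+\infty$ is admissible with $x=0$ and $\tau=\Gamma(2\kappa)/(1-2\kappa)$, so that $\nu(\alpha\,\cdot)$ has the law of $\alpha^{1+\kappa}\nu$ for all $\alpha>0$. At this critical point disorder neither dies out nor grows under a change of scale.

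\subsection{Two-dimensional wetting and nearby models}
\label{sec:wetting}

Consider the waiting time distribution defined by $\sum_{s\ge1}p(s)z^s=1-(1-z)^\kappa$. It gives $u(t)=\Gamma(t+\kappa)/[\Gamma(\kappa)\,t!]$ and $F_o(h)\sim h^{1/\kappa}$ as $h\downarrow0$.

For $\kappa=1/2$ this is the law of half the return time of the simple random walk, and the model describes two-dimensional wetting up to a translation of $h$. The expansion of the complete elliptic integral gives $\sum_{t\ge0}u(t)^2z^t=\frac1\pi\ln\frac{16}{1-z}+o(1)$ as $z\uparrow1$. Hence $F_2(\beta)\sim16\,e^{-\pi-\pi/\sigma^2(\beta)}$, and theorem \ref{th:main} becomes
\begin{equation*}
h_c(\beta)\sim4\sqrt{x_{1/2}}\,\exp\bigg(-\frac{\pi}{2}-\frac{\pi}{2\sigma^2(\beta)}\bigg)\qquad\mbox{as }\beta\downarrow0.
\end{equation*}
For Gaussian charges the right-hand side is equivalent to $4\sqrt{x_{1/2}}\,e^{-\pi/4}e^{-\pi/(2\beta^2)}$. The result of Ref.\ \cite{BL} for this model is $\lim_{\beta\downarrow0}\beta^2\ln h_c(\beta)=-\pi/2$.

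For $9/20\le\kappa<1/2$, Gautschi's inequality $(t+1)^{\kappa-1}\le\Gamma(t+\kappa)/t!\le t^{\kappa-1}$ shows that we can take $K=3$. Thus case (ii) applies for all $\kappa$ close enough to $1/2$. Equation (\ref{defF2}) shows that $F_2(\beta)^{1-2\kappa}$ is asymptotically proportional to $\beta-\beta_2$, so that for some $C\in(0,+\infty)$
\begin{equation*}
h_c(\beta)\sim C\,(\beta-\beta_2)^{\frac{\kappa}{1-2\kappa}}\qquad\mbox{as }\beta\downarrow\beta_2.
\end{equation*}
By monotonicity, the critical point is shifted if and only if $\beta>\beta_2$. For Gaussian charges the threshold is given by $e^{-\beta_2^2}=1-\Gamma(1-\kappa)^2/\Gamma(1-2\kappa)$. We point out that in related models the second moment threshold has been expected not to be sharp as soon as one leaves the marginal exponent (see \cite{AB}, section 2.1, and \cite{JL}, section 2.1).

\section{Proofs}
\label{sec:proof}

We first relate the free energy to the partition function of one block, and we deduce theorem \ref{th:comp}. We then prove theorem \ref{th:limit}, and finally theorem \ref{th:main}.

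The letters $c$ and $C$ denote positive finite constants that may change from line to line, and $\asymp$ denotes equality up to such constants. We use two properties of a positive regularly varying sequence $\phi$ of index $\iota$ without further mention (see \cite{RV}, theorems 1.5.6 and 1.5.11). For every $\delta>0$ Potter's bounds give $c(t/s)^{\iota-\delta}\le\phi(t)/\phi(s)\le C(t/s)^{\iota+\delta}$ for $1\le s\le t$. If $\iota>-1$, then $\sum_{s=1}^t\phi(s)\asymp t\phi(t)$. These properties apply to $p$, $\sqrt p$, $\Q$, and $u$ because
\begin{equation}
\label{basic}
\Q(t)\sim\frac{t\,p(t)}{\kappa},\qquad t\,u(t)\,\Q(t)\to\frac1{\Gamma(\kappa)\Gamma(1-\kappa)},\qquad h\sim\Gamma(1-\kappa)\,\Q\big(1/F_o(h)\big)
\end{equation}
as $t\uparrow\infty$ and $h\downarrow0$. The first and third relations follow from Karamata's theorems, and the second is Doney's renewal theorem (see \cite{Doney}, theorem B). In particular $t^2p(t)u(t)$ has a positive finite limit, and $h\asymp\Q(1/F_o(h))$ for $0<h\le1$.

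Set $u_h(t):=\EE[e^{hN_t}U_t]$, so that $\Ed[Z_{a,b}]=e^hu_h(b-a)$. The next lemma is proved in appendix \ref{app:pure}.

\begin{lemma}
\label{lem:pure}
Given $\kappa'\in(0,\kappa)$ and $R>0$, there exists $C$ such that
\begin{equation*}
u(t)\le u_h(t)\le u(t)\big[1+C(tF_o(h))^{\kappa'}\big]\qquad\mbox{if }0\le h\le1\mbox{ and }tF_o(h)\le R.
\end{equation*}
If $h\ge0$, $t\uparrow\infty$, and $tF_o(h)\to z<+\infty$, then $u_h(t)/u(t)\to\mathcal{E}(z):=\sum_{k\ge0}\Gamma(\kappa)z^{k\kappa}/\Gamma(k\kappa+\kappa)$.
\end{lemma}

\subsection{Finite-size estimates}

In this section and in the next one, constants depend neither on the law of the charges nor on $\beta$ and $h$. Put $r_o:=1/(1+\kappa)$. For intervals $I$ and $J$, let $Z(I,J)$ be the sum of $Z_{a,b}$ over the integers $a\in I$ and $b\in J$ with $a\le b$. We work with the block variables
\begin{equation*}
Y_\ell:=p(\ell)\,Z\big([1,\ell],[1,\ell]\big),\qquad X_\ell:=\sum_{1\le a\le b\le\ell}\sqrt{p(a)\,p(\ell+1-b)}\;Z_{a,b}.
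\end{equation*}
We write $Y_\ell(h)$ and $X_\ell(h)$ when $h$ has to be displayed. By (\ref{basic}) we have $\Ed[Y_\ell(0)]\asymp1$. The first lemma is a version of the fractional moment criterion of Refs.\ \cite{DGLT,Tcoarse,GLT1}.

\begin{lemma}
\label{lem:deloc}
For each $r\in(r_o,1)$ there exists $\eta_r>0$ such that $F(\beta,h)=0$ if $\Ed[X_\ell^r]\le\eta_r$ for some $\ell\ge1$.
\end{lemma}

\begin{proof}
Pick $\iota<1+\kappa$ with $\iota r>1$ and cut $\mathbb{Z}$ into the blocks $I_i:=((i-1)\ell,i\ell]$. Consider a jump from the $d$th last site of $I_i$ to the $a$th site of $I_{i+j}$, with $j\ge1$. Its length is $s=(j-1)\ell+d+a-1\ge j\max\{a,d\}$, so that
\begin{equation}
\label{jump}
p(s)\le Cj^{-\iota}\sqrt{p(d)\,p(a)}.
\end{equation}
Let $X^{(i)}$ be the translate of $X_\ell$ to $I_i$. The origin and $k\ell$ are last sites of their blocks. Sorting configurations by the blocks they visit, we find
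\begin{equation*}
Z^c_{k\ell}\le\sum_{n\ge1}\ \sum_{0=i_0<\cdots<i_n=k}\ \prod_{j=1}^nC(i_j-i_{j-1})^{-\iota}X^{(i_j)}.
\end{equation*}
The $X^{(i)}$ are independent and $z\mapsto z^r$ is subadditive. Hence $\Ed[(Z^c_{k\ell})^r]\le1$ for all $k$ as soon as $C^r\,\Ed[X_\ell^r]\sum_{j\ge1}j^{-\iota r}\le1/2$. Jensen's inequality then gives $F(\beta,h)=0$.
\end{proof}

Parts (a) and (b) of the second lemma come from the rare stretch strategy \cite{BG,GTsmooth}.

\begin{lemma}
\label{lem:block}
Let $r\in(0,r_o)$ and write $F:=F(\beta,h)$. For all $\ell\ge1$
\begin{enumerate}[{\upshape(a)}]
\item $\ell F\ge\Ed[\ln(1+Y_\ell)]-C$;
\item $\Ed[Y_\ell^r]\le C+C(\ell F)^{1-r}\,\Ed[Y_\ell]^r$;
\item $(\ell-m)F\le\Ed[\ln(1+Y_\ell)]+C\ln(\ell/m)$ for every integer $m$ with $1\le m\le\ell/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Pick $\iota\in(1+\kappa,1/r)$, and let $y>0$ be such that $\varrho:=\Pd[Y_\ell\ge y]>0$. Let $Y^{(i)}$ be the translate of $Y_\ell$ to $I_i$. Let $i_1<i_2<\cdots$ be the positive indices for which $Y^{(i)}\ge y$, and put $i_0:=0$. A jump from $I_i$ to $I_{i+j}$ has length at most $2j\ell$, so its probability is at least $cj^{-\iota}p(\ell)$. Keeping only the configurations that visit exactly the selected blocks before their endpoint, we get
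\begin{equation*}
Z^c_{i_n\ell+1}\ge c\,p(\ell)\,\xi_{i_n\ell+1}\prod_{k=1}^nc\,(i_k-i_{k-1})^{-\iota}\,Y^{(i_k)}.
\end{equation*}
We have $\prod_{k=1}^n(i_k-i_{k-1})\le(i_n/n)^n$, and $i_n/n\to1/\varrho$ almost surely. The law of large numbers therefore yields
\begin{equation*}
\ell F\ge\Ed\big[\one_{\{Y_\ell\ge y\}}\ln(c\varrho^\iota Y_\ell)\big].
\end{equation*}
The choice $y=1$ gives (a), which is trivial if $Y_\ell<1$ almost surely. For general $y$ we see that either $c\varrho^\iota y\le e$ or $\varrho\le\ell F$. Together with Markov's inequality this gives
\begin{equation*}
\Pd[Y_\ell\ge y]\le\min\{1,Cy^{-1/\iota}\}+\min\{\ell F,\Ed[Y_\ell]/y\}
\end{equation*}
for all $y>0$. Integration against $ry^{r-1}dy$ proves (b).

For (c), put $n:=\ell-m$ and cut $(0,kn]$ at points $0=t_0<t_1<\cdots<t_k=kn$. Let $X(t_{i-1},t_i)$ be the translate of $X_{t_i-t_{i-1}}$ to $(t_{i-1},t_i]$. The bound (\ref{jump}) without the factor $j^{-\iota}$ holds for blocks of any lengths, so that
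\begin{equation*}
\ln Z_{kn}^c\le\sum_{i=1}^k\ln\big[1+CX(t_{i-1},t_i)\big].
\end{equation*}
Choose $t_1,\ldots,t_{k-1}$ independently, with $t_i$ uniform among the integers of $(in-m,in]$. The sum of $\sqrt p$ over $m$ distinct integers is at most $Cm\sqrt{p(m)}$. Hence, for $1<i<k$, the average of $X(t_{i-1},t_i)$ over the cuts is at most $Cp(m)/p(\ell)\le C(\ell/m)^2$ times a translate of $Y_\ell$. We average the last display over the cuts, use the concavity of the logarithm, take $\Ed$, divide by $k$, and send $k$ to infinity. The result is (c).
\end{proof}

To pass from $Y_\ell$ to $X_\ell$ we split $X_\ell$ into dyadic pieces. For $0\le i,j\le\log_2\ell$ put $\ell_i:=\lfloor2^{-i}\ell\rfloor$ and
\begin{equation*}
X_{i,j}:=\sqrt{p(\ell_i)\,p(\ell_j)}\;Z\big([1,\ell_i],(\ell-\ell_j,\ell]\big).
\end{equation*}
With $\delta_o:=(1-\kappa)/4$ we have
\begin{equation}
\label{pieces}
X_\ell\le C\sum_{i,j}X_{i,j},\qquad X_{i,j}\le C\min\big\{X_\ell,2^{i+j}Y_\ell\big\},\qquad \Ed[X_{i,j}(0)]\le C2^{-\delta_o(i+j)}.
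\end{equation}
The first two inequalities are Potter's bounds. For the third, observe that at $h=0$ the mean of $Z([1,\ell_i],(\ell-\ell_j,\ell])$ is at most $C\ell_i\ell_ju(\ell)$. Indeed, if $i,j\ge2$, then every term has $b-a\ge\ell/2$, and otherwise we use $\sum_{t=0}^\ell u(t)\le C\ell u(\ell)$. It remains to note that $t\sqrt{p(t)}$ varies regularly with index $2\delta_o$.

\subsection{Proof of theorem \ref{th:comp}}

A small free energy controls the moments of order below $r_o$ by lemma \ref{lem:block}, whereas lemma \ref{lem:deloc} asks for a moment of order above $r_o$. We bridge the gap by interpolating between $h$ and $-h$.

Fix $\alpha\in(0,1/2)$ with $(1-2\alpha)(1+\epsilon)>1$. Fix $r<r_o$ so close to $r_o$ that the number $\bar r$ defined by $1/\bar r=(1-\alpha)/r+\alpha$ lies in $(r_o,1)$. Fix an integer $k\ge4/(\alpha\delta_o)$. It suffices to find $c_*>0$ such that for $0<h\le1$
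\begin{equation}
\label{goal}
F(\beta,h)\le c_*F_o(h)\quad\mbox{implies}\quad F\big(\beta,(1-2\alpha)h\big)=0,
\end{equation}
because the conclusion entails $h<(1+\epsilon)h_c(\beta)$.

Let $R\ge1$ be a number to be chosen, on which the constants $c$ and $C$ below do not depend. Put $m:=\lceil R/F_o(h)\rceil$. At binding energy $-h$ we have $\sum_{t\ge0}\Ed[Z_{0,t}]=\sum_{n\ge1}e^{-hn}\le1/h$, so that
\begin{equation*}
\sum_{\ell=m+1}^{2m}\Ed[X_\ell(-h)]\le\frac1h\Bigg[\sum_{a=1}^{2m}\sqrt{p(a)}\Bigg]^2\le\frac{Cm\Q(m)}h\le CmR^{-\kappa/2}.
\end{equation*}
Thus we can pick $\ell\in(m,2m]$ with $\Ed[X_\ell(-h)]\le CR^{-\kappa/2}$. Now (\ref{pieces}) provides two bounds for $\Ed[X_{i,j}(-h)]$, and their geometric mean is
\begin{equation}
\label{minus}
\Ed[X_{i,j}(-h)]\le CR^{-\kappa/4}\,2^{-\delta_o(i+j)/2}.
\end{equation}

Next we work at binding energy $h$ and write $\|V\|_r:=\Ed[V^r]^{1/r}$. Place translates of $X_{i,j}$ and $X_{j,i}$ alternately in the blocks $I_1,\ldots,I_{2k}$ and call them $V_1,\ldots,V_{2k}$. They are independent, and they are identically distributed by reflection symmetry. The jump that joins configurations counted by $V_1$ and $V_2$ is shorter than $2\ell_j$, so it has probability at least $c\,p(\ell_j)$. The next one has probability at least $c\,p(\ell_i)$, and so on. It follows that
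\begin{equation*}
Y_{2k\ell}\ge\frac{p(2k\ell)}{p(\ell_i)}\prod_{n=1}^{2k}cV_n\ge c\,4^{-i}\prod_{n=1}^{2k}V_n.
\end{equation*}
We have $2k\ell F_o(h)\le8kR$, so $\Ed[Y_{2k\ell}(h)]$ is bounded in terms of $R$ by lemma \ref{lem:pure}. Suppose that $F(\beta,h)\le c_*F_o(h)$, with $c_*$ small enough in terms of $R$. Then lemma \ref{lem:block}(b) gives $\|Y_{2k\ell}(h)\|_r\le C$, and hence
\begin{equation}
\label{plus}
\|X_{i,j}(h)\|_r\le C\,2^{i/k}.
\end{equation}

The variable $X_{i,j}$ is a log-convex function of $h$, since it is a positive combination of exponentials. H\"older's inequality, (\ref{minus}), and (\ref{plus}) give
\begin{equation*}
\big\|X_{i,j}\big((1-2\alpha)h\big)\big\|_{\bar r}\le\|X_{i,j}(h)\|_r^{1-\alpha}\,\|X_{i,j}(-h)\|_1^\alpha\le CR^{-\alpha\kappa/4}\,2^{-\alpha\delta_o(i+j)/4}.
\end{equation*}
Summing the $\bar r$th powers we obtain $\Ed[X_\ell((1-2\alpha)h)^{\bar r}]\le CR^{-\bar r\alpha\kappa/4}$. We choose $R$ so that this is at most $\eta_{\bar r}$, and then we choose $c_*$. Lemma \ref{lem:deloc} proves (\ref{goal}).\qed

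\subsection{Proof of theorem \ref{th:limit}}
\label{sec:lindeberg}

From now on assumption \ref{ass3} holds. We drop the index $n$ from $(\beta_n,h_n,L_n)$, and constants may depend on the admissible sequence. The next two lemmas are proved in appendices \ref{app:third} and \ref{app:second}.

\begin{lemma}
\label{lem:third}
Given an admissible sequence and $R\ge1$, there exist $\theta$ and $C$ such that for all large $n$ and all $1\le a\le\ell\le RL$
\begin{equation*}
\Ed\Big[Z\big([1,a],[1,\ell]\big)^3\Big]\le Ce^{3\theta\ell/L}\,(\ell/a)^{1/5}\,\big[a\,\ell\,u(\ell)\big]^3.
\end{equation*}
If $h_n=0$ for all $n$, then $C$ does not depend on $R$ and we can take for $\theta$ a number $\theta_o$ that does not depend on $R$ and satisfies $16\,\theta_o(1-2\kappa)<1$.
\end{lemma}

\begin{lemma}
\label{lem:second}
Consider an admissible sequence.
\begin{enumerate}[{\upshape(a)}]
\item If $I$ is a bounded interval and $\nu_n^I$ is the restriction of $\nu_n$ to $I\times I$, then the measures $\Ed[\nu_n^I]$ and $\Ed[\nu_n^I\otimes\nu_n^I]$ converge weakly. The limits depend only on $\kappa$, $x$, $\tau$, and $I$.
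\item $\liminf_{n\uparrow\infty}\mathrm{Var}[Y_{\lfloor RL\rfloor}]>0$ for some $R$.
\item If $\tau=0$ and $h_n=0$ for all $n$, then $\liminf_{n\uparrow\infty}\Ed[Y_{\lfloor RL\rfloor}^2]>e^{R/2}$ for arbitrarily large values of $R$.
\end{enumerate}
\end{lemma}

We show that the first two moments determine the limit by exchanging one block at a time. Lindeberg's method was brought to critical disordered systems in Ref.\ \cite{CSZ}, and the exchange of time blocks between two limits is due to Tsai \cite{Tsai}. Here the positivity of all terms makes a third moment sufficient.

Fix $R\ge1$ and a continuous function $f\ge0$ on the triangle $\{0\le a\le b\le R\}$, and let $\nu_n(f)$ be its integral over the triangle. The mean of $\nu_n(f)$ is bounded. Consider a second admissible sequence with the same $\kappa$, $x$, and $\tau$, possibly for another model, and mark its objects with a prime. After passing to subsequences, $\nu_n(f)$ and $\nu_n'(f)$ converge in law to some $W$ and $W'$. We prove that $W$ and $W'$ have the same law. This gives convergence and universality in theorem \ref{th:limit}. With $f=1$ it also shows that $Y_{\lfloor RL\rfloor}$ has a limit in law that depends only on $\kappa$, $x$, $\tau$, and $R$. Lemmas \ref{lem:third} and \ref{lem:second}(b) then show that $\nu$ is not deterministic.

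Fix an integer $m\ge1$, put $t_i:=iR/m$, and let $\nu_{n,i}$ be the restriction of $\nu_n$ to $(t_{i-1},t_i]^2$. Along further subsequences these independent measures converge in law to independent finite measures $\nu^1,\ldots,\nu^m$, and likewise for the primed ones. We take all $2m$ limits independent. By lemmas \ref{lem:third} and \ref{lem:second}(a), $\nu^i$ and $\nu'^i$ have the same first and second moment measures.

Given a kernel $q\ge0$ and measures $\rho_i$ on $\{t_{i-1}\le a\le b\le t_i\}$, define their concatenation by
\begin{equation*}
\mathcal{C}_q(\rho_1,\ldots,\rho_m)(f):=\sum_{k\ge1}\sum_{i_1<\cdots<i_k}\int f(a_1,b_k)\prod_{j=1}^{k-1}q(a_{j+1}-b_j)\prod_{j=1}^k\rho_{i_j}(da_j,db_j).
\end{equation*}
With $q_n(t):=p(tL)/p(L)$ we have the identity $\nu_n(f)=\mathcal{C}_{q_n}(\nu_{n,1},\ldots,\nu_{n,m})(f)$. Put $q(t):=t^{-1-\kappa}$ for $t>0$ and $q(0):=0$. We claim that $W$ has the law of $\mathcal{C}_q(\nu^1,\ldots,\nu^m)(f)$.

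To see this, multiply $q_n$ and $q$ by $\chi(t/\delta)$, where $\chi$ is continuous, non-decreasing, zero on $[0,1]$, and one on $[2,+\infty)$. The truncated kernels converge uniformly to a continuous function, so the truncated concatenations converge in law. The truncation affects only configurations with a jump of length at most $2\delta L$ across a block boundary. By lemma \ref{lem:pure} their mean contribution to $\nu_n(f)$ is at most
\begin{equation*}
Cm\,p(L)\,[Lu(L)]^2\sum_{s\le2\delta L}s\,p(s),
\end{equation*}
whose limit superior is at most $Cm\delta^{1-\kappa}$. We send $\delta$ to zero and use monotone convergence in the limit. This proves the claim.

The same argument applies to the first $i$ blocks and to the last $m-i$ blocks. Let $A(z)$ be the mass that $\mathcal{C}_q(\nu^1,\ldots,\nu^i)$ gives to $\{b\ge t_i-z\}$. Let $A'(z)$ be the mass that $\mathcal{C}_q(\nu'^{i+1},\ldots,\nu'^m)$ gives to $\{a\le t_i+z\}$. Lemma \ref{lem:third}, translation and reflection symmetry, and Fatou's lemma give
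\begin{equation}
\label{edge}
\|A(z)\|_3\le Cz^{14/15},\qquad\|A'(z)\|_3\le Cz^{14/15}
\end{equation}
for all $z>0$, with $C$ independent of $m$ and $i$.

Now set $W_i:=\mathcal{C}_q(\nu^1,\ldots,\nu^i,\nu'^{i+1},\ldots,\nu'^m)(f)$, so that $W_m$ has the law of $W$ and $W_0$ that of $W'$. Write $W_i=V+\Delta$ and $W_{i-1}=V+\Delta'$, where $V$ collects the terms that do not use the $i$th block. Given the other blocks, $\Delta$ and $\Delta'$ are the integrals of one non-negative function against $\nu^i$ and $\nu'^i$. Hence they have the same first two conditional moments. If $\phi$ is bounded and has three bounded continuous derivatives, Taylor's formula gives
\begin{equation*}
\big|\Ed[\phi(W_i)]-\Ed[\phi(W_{i-1})]\big|\le C\,\Ed\big[\Delta^3+\Delta'^3\big].
\end{equation*}
A term of $\Delta$ either ends in the $i$th block or leaves it by a jump. Since $q(t)\le2\int_t^\infty z^{-2-\kappa}dz$, we have
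\begin{equation*}
\Delta\le CA(R/m)+C\int_0^\infty z^{-2-\kappa}\,A\big(\min\{z,R/m\}\big)\,A'(z)\,dz.
\end{equation*}
The processes $A$ and $A'$ are independent. Minkowski's inequality and (\ref{edge}) give $\|\Delta\|_3\le Cm^{\kappa-13/15}\le Cm^{-11/30}$. The symmetric argument at $t_{i-1}$ gives the same bound for $\Delta'$. Summing over $i$ we find $|\Ed[\phi(W)]-\Ed[\phi(W')]|\le Cm^{-1/10}$, and $m$ is arbitrary.\qed

\subsection{Proof of theorem \ref{th:main}: convergence and an upper bound}

Let $\beta_n\downarrow\beta_2$ and $L_n:=1/F_2(\beta_n)$. If $h_n\ge0$ and $L_nF_o(h_n)\to x$, then the sequence is admissible with $\tau=0$ by (\ref{defF2}). Since $Y_{\lfloor RL\rfloor}$ has bounded mean, section \ref{sec:lindeberg} shows that
\begin{equation*}
\Psi(R,x):=\lim_{n\uparrow\infty}\Ed\big[\ln(1+Y_{\lfloor RL\rfloor})\big]
\end{equation*}
exists and depends only on $\kappa$, $R$, and $x$. For $R\ge3$, parts (a) and (c) of lemma \ref{lem:block} with $m=\lfloor L\rfloor$ give
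\begin{equation*}
\frac{\Psi(R,x)-C}{R}\le\liminf_{n\uparrow\infty}LF(\beta,h)\le\limsup_{n\uparrow\infty}LF(\beta,h)\le\frac{\Psi(R,x)+C\ln R}{R-1}.
\end{equation*}
The middle terms lie in $[0,x]$. Sending $R$ to infinity proves part (b) of the theorem with $\Phi_\kappa(x):=\lim_{R\uparrow+\infty}\Psi(R,x)/R$. This function is non-decreasing. By (\ref{basic}) the choice $h=z\,\Gamma(1-\kappa)\Q(L)$ corresponds to $x=z^{1/\kappa}$. Hence $z\mapsto\Phi_\kappa(z^{1/\kappa})$ is convex, and $\Phi_\kappa$ is continuous on $(0,+\infty)$.

Put $x_\kappa:=\sup\{x\ge0:\Phi_\kappa(x)=0\}$, so that part (c) holds. Given $x>0$, choose $h$ with $LF_o(h)=x$. If $x>x_\kappa$, then $F(\beta,h)>0$ for large $n$, and so $h_c(\beta)<h$. If $x<x_\kappa$, then $F(\beta,h)/F_o(h)\to0$. In this case theorem \ref{th:comp} gives $h_c(\beta)>h/(1+\epsilon)$ for every $\epsilon>0$ and all large $n$, and we have $LF_o(h/(1+\epsilon))\to x(1+\epsilon)^{-1/\kappa}$. We conclude that $LF_o(h_c(\beta))\to x_\kappa$. It remains to prove that $0<x_\kappa<+\infty$.

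For the upper bound take $\ell:=\lfloor L\rfloor$ and $\delta>0$. Let $Y^\sharp$ be the contribution to $Y_\ell(0)$ of the sets $\Lambda$ with more than $\delta/\Q(\ell)$ points. The weights $w(\Lambda)$ of the sets with given minimum and cardinality sum to 1, so that
\begin{equation*}
\Ed[Y_\ell(0)-Y^\sharp]\le\delta\,\ell p(\ell)/\Q(\ell)\le C\delta.
\end{equation*}
Thus $\Ed[Y^\sharp]\ge c$ for a small fixed $\delta$. The second moment of $Y^\sharp$ is bounded by lemma \ref{lem:third}, so the Paley-Zygmund inequality gives $\Pd[Y^\sharp\ge c]\ge c$. Since $Y_\ell(h)\ge e^{\delta h/\Q(\ell)}Y^\sharp$, lemma \ref{lem:block}(a) yields $\Phi_\kappa(x)\ge cx^\kappa-C$ with constants independent of $x$. Hence $x_\kappa<+\infty$.

\subsection{Proof of theorem \ref{th:main}: a lower bound}

In this section $Y_\ell$ is evaluated at $h=0$. The constants in the next two lemmas depend only on $p$ and on the exponent $q$.

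\begin{lemma}
\label{lem:small}
There exists $\eta\in(0,1)$ such that $\Pd[Y_\ell>\eta]\le\eta$ implies $h_c(\beta)\ge\eta\,\Q(\ell)$.
\end{lemma}

\begin{proof}
Fix $r\in(r_o,1)$ and put $h:=\eta\Q(\ell)$. By (\ref{pieces}), for every $J\ge1$ there is a constant $C_J$ such that
\begin{equation*}
X_\ell(h)\le\big[X_\ell(h)-X_\ell(0)\big]+C\sum_{i+j>J}X_{i,j}(0)+C_JY_\ell.
\end{equation*}
The mean of the second term is small for large $J$, uniformly in $\ell$. As $\eta\downarrow0$, both $h$ and $\ell F_o(h)$ go to zero uniformly in $\ell$. So does the mean of the first term, by lemma \ref{lem:pure} and $\Ed[X_\ell(0)]\le C$. Finally, H\"older's inequality gives $\Ed[Y_\ell^r]\le\eta^r+C\eta^{1-r}$. Choosing first $J$ and then $\eta$ we get $\Ed[X_\ell(h)^r]\le\eta_r$, and lemma \ref{lem:deloc} applies.
\end{proof}

The next lemma turns a heavy tail at one scale into smallness at a larger scale. It uses stretches of charges that are absent from a typical sample but are likely to appear along the renewal set once the charges are size-biased. We borrow this idea from the work of Junk and Lacoin on directed polymers \cite{JL}.

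\begin{lemma}
\label{lem:tail}
Let $1<q<1/(1-\kappa)$. There exists $A\ge1$ such that, if $\Pd[Y_m\ge y]\ge(A/y)^q$ for some $m\ge1$ and $y>0$, then $h_c(\beta)\ge\eta\,\Q(my^q)$.
\end{lemma}

\begin{proof}
Put $E:=\{Y_m\ge y\}$, $\varrho:=\Pd[E]$, $\mu:=\Ed[Y_m\one_E]$, and $\kappa':=1-1/q\in(0,\kappa)$. The hypothesis gives
\begin{equation}
\label{mu}
A\varrho^{\kappa'}\le y\varrho\le\mu\le C.
\end{equation}
Hence $k:=\lfloor\eta/(2\varrho)\rfloor\ge1$ if $A$ is large. Put $\ell:=km\le my^q$, and call $((i-1)m,im]$ the $i$th window. Let $G$ be the event that the translate of $E$ occurs in none of the first $k$ windows. Then $\Pd[G]\ge1-\eta/2$. By lemma \ref{lem:small} and Markov's inequality, it suffices to show that $\Ed[Y_\ell\one_G]\le\eta^2/2$.

We have $Y_\ell\le(C/\ell)\sum_{a=1}^\ell M_a$ with $M_a:=\sum_{b=a}^\ell Z_{a,b}\,\Q(\ell-b)$. For $\Lambda\subseteq\{1,\ldots,m\}$ put $\phi(\Lambda):=\Ed[\xi_\Lambda\one_E]\in[0,1]$, where $\xi_\emptyset:=1$. Let $\EE_a$ refer to the renewal process started at $a$, and let $\Lambda_i$ be its trace on the $i$th window, translated back to the first one. Independence of the charges in different windows gives
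\begin{equation*}
\Ed[M_a\one_G]=\EE_a\Bigg[\prod_{i=1}^k\big(1-\phi(\Lambda_i)\big)\Bigg].
\end{equation*}

We define renewal times $\varsigma_0:=a,\varsigma_1,\ldots$ as follows. If $\varsigma_j$ lies in window $i$, we call window $i+2$ a trial, and $\varsigma_{j+1}$ is the first renewal beyond this trial. Condition on the past up to $\varsigma_j$ and sum over the last renewal before the trial. The probability that the trace on the trial equals a given non-empty set $\Lambda$ is then at least
\begin{equation*}
\Bigg[\sum_{t=0}^mu(t)\Bigg]c\,p(m)\,w(\Lambda)\,\Q(m)\ge c\,p(m)\,w(\Lambda).
\end{equation*}
Since $p(m)\sum_{\Lambda\ne\emptyset}w(\Lambda)\phi(\Lambda)=\mu$, each trial contributes a factor whose conditional mean is at most $1-c\mu$. If $\varsigma_J\le\ell$, then $J$ trials lie among the first $k$ windows. Therefore
\begin{equation*}
\Ed[M_a\one_G]\le e^{-c\mu J}+\PP_a[\varsigma_J>\ell].
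\end{equation*}
The mean number of waiting times used to reach $\varsigma_J$ is at most $J\sum_{t=0}^{3m}u(t)\le CJ/\Q(m)$. With $D:=\ell+1-a$ we have $\EE[\min\{S_1,D\}]\le CD\Q(D)$. Wald's identity for the truncated waiting times and Markov's inequality give $\PP_a[\varsigma_J>\ell]\le CJ\Q(D)/\Q(m)$. We average over $a$ and obtain
\begin{equation*}
\Ed[Y_\ell\one_G]\le Ce^{-c\mu J}+CJ\,\frac{\Q(\ell)}{\Q(m)}\le Ce^{-c\mu J}+CJ\varrho^{\kappa'}.
\end{equation*}
By (\ref{mu}), the choice $J:=\lceil\sqrt A/\mu\rceil$ makes this at most $Ce^{-c\sqrt A}+C/\sqrt A$. This is below $\eta^2/2$ for large $A$.
\end{proof}

We can now prove that $x_\kappa>0$. Consider the admissible sequence $(\beta_n,0,L_n)$ with $L_n=1/F_2(\beta_n)$. We have
\begin{equation*}
0\le2-\frac1{1-\kappa}\le2(1-2\kappa)<\frac1{8\theta_o},
\end{equation*}
so we can fix $q\in(1,1/(1-\kappa))$ with $0<4\theta_o(2-q)<1/2$. Let $A$ be given by lemma \ref{lem:tail}. Put $m:=\lfloor RL\rfloor$ and $y_o:=e^{4\theta_oR}$. By lemmas \ref{lem:third} and \ref{lem:second}(c) we can fix $R$ so large that for all large $n$
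\begin{equation*}
\Ed[Y_m^3]\le y_o,\qquad\Ed[Y_m^2]>e^{R/2}>\frac{2A^q}{2-q}\,y_o^{2-q}+1.
\end{equation*}
On the other hand,
\begin{equation*}
\Ed[Y_m^2]\le\int_0^{y_o}2y\,\Pd[Y_m\ge y]\,dy+\frac{\Ed[Y_m^3]}{y_o}.
\end{equation*}
Hence some $y\le y_o$ satisfies $\Pd[Y_m\ge y]\ge(A/y)^q$. Lemma \ref{lem:tail} gives $h_c(\beta)\ge\eta\,\Q(Ry_o^qL)\ge c\,\Q(L)$ for all large $n$. By (\ref{basic}) this means that $x_\kappa>0$, and the proof of theorem \ref{th:main} is complete.\qed

\appendix

\section{Proof of lemma \ref{lem:pure}}
\label{app:pure}

The cases $t=0$ and $h=0$ are trivial. Otherwise we expand $e^{hU_i}=1+(e^h-1)U_i$ for $0<i<t$ and find
\begin{equation*}
u_h(t)=e^h\sum_{k\ge0}(e^h-1)^k\,u^{(k)}(t),\qquad u^{(k)}(t):=\sum_{\substack{s_0,\ldots,s_k\ge1\\ s_0+\cdots+s_k=t}}\ \prod_{i=0}^ku(s_i).
\end{equation*}
One of the $s_i$ is at least $t/(k+1)$, and for it $u(s_i)\le C(k+1)u(t)$. For the others we use $u(s)\le Cu(t)(s/t)^{\kappa'-1}$ and bound the sum by a Dirichlet integral. This gives for $k\ge1$
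\begin{equation*}
u^{(k)}(t)\le u(t)\,\frac{[Ctu(t)]^k}{\Gamma(k\kappa'+1)}.
\end{equation*}
By (\ref{basic}) we have $h\le Ch\,tu(t)\le C\Q(1/F_o(h))/\Q(t)\le C(tF_o(h))^{\kappa'}$ when $tF_o(h)\le R$. The first claim follows.

For fixed $k$ a Riemann sum gives $u^{(k)}(t)\sim u(t)[\Gamma(\kappa)tu(t)]^k\,\Gamma(\kappa)/\Gamma(k\kappa+\kappa)$. If $tF_o(h)\to z$, then $h\to0$ and $h\,\Gamma(\kappa)tu(t)\to z^\kappa$ by (\ref{basic}). Dominated convergence proves the second claim.\qed

\section{Proof of lemma \ref{lem:third}}
\label{app:third}

Write $\xi_i=e^h(1+\zeta_i)$, where the $\zeta_i$ are independent and centered with variance $\sigma^2:=\sigma^2(\beta)$. For finitely supported functions $f$ and $g$, expanding the products gives
\begin{align}
\nonumber
e^{-h}\sum_{a\le b}f(a)g(b)Z_{a,b}={}&\sum_{a\le b}f(a)g(b)u_h(b-a)\\
\label{chaos}
&+\sum_{k\ge1}\sum_{t_1<\cdots<t_k}f^+(t_1)\,g^-(t_k)\prod_{i=2}^ku_h(t_i-t_{i-1})\prod_{i=1}^k\zeta_{t_i},
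\end{align}
where $f^+(t):=\sum_{a\le t}f(a)u_h(t-a)$ and $g^-(t):=\sum_{b\ge t}g(b)u_h(b-t)$. Under assumption \ref{ass3} there exists $B\ge1$, equal to $K^2$ in case (ii), such that
\begin{equation}
\label{potter}
B^{-1}(t/s)^{-11/20}\le u(t)/u(s)\le B\,(t/s)^{-9/20}\qquad\mbox{for }1\le s\le t.
\end{equation}

\textit{Choice of the constants.} A constant $C_o$ that depends only on $B$ appears in (\ref{contract}) below. We fix $\theta_o\ge4$, depending only on $B$, so large that
\begin{equation*}
\varepsilon:=\frac{24B^2}{\ln(\theta_o/2)}\le\frac1{2C_o}.
\end{equation*}
In case (ii) we have $\sum_{t\ge1}u(t)^2\ge K^{-2}/(1-2\kappa)$, so that $\beta_2$ is small when $\kappa$ is close to $1/2$. We choose $\kappa_o$ so that $\kappa_o<\kappa<1/2$ implies $16\,\theta_o(1-2\kappa)<1$, $\beta_2<+\infty$, and $|\Ed[\zeta_0^3]|<\varepsilon$ at $\beta_2$. In both cases $|\Ed[\zeta_0^3]|\le\varepsilon$ for large $n$.

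\textit{Two replicas.} For $\theta\ge\theta_o$ put $\hat u(t):=u_h(t)e^{-\theta t/(2L)}\one_{\{t\le2RL\}}$ and
\begin{equation*}
D(j):=\sigma^{-2}-\sum_{t=1}^j\hat u(t)^2.
\end{equation*}
We claim that for a suitable $\theta$ and all large $n$
\begin{equation}
\label{Dbound}
\hat u\le2u,\qquad D(j)\ge j\,u(j)^2/\varepsilon\quad\mbox{for }1\le j\le4RL.
\end{equation}
Put $j':=\min\{j,L/\theta_o\}$. The difference $e^{-t/L}-\one_{\{t\le j\}}e^{-\theta t/L}$ is non-negative for all $t\ge1$, and it is at least $1/6$ for $j'<t\le L$. By the inequality in (\ref{adm}), lemma \ref{lem:pure} with $\kappa'=2/5$, and (\ref{potter}),
\begin{align*}
D(j)&\ge\frac16\sum_{j'<t\le L}u(t)^2-C\sum_{1\le t\le2RL}u(t)^2(t/L)^{2/5}e^{-\theta t/L}\\
&\ge\frac16\sum_{j'<t\le L}u(t)^2-C\theta^{-3/10}Lu(L)^2.
\end{align*}
The last sum is at least $cLu(L)^2$ because $j'\le L/4$. Hence for large $\theta$ we have $D(j)\ge\frac1{12}\sum_{j'<t\le L}u(t)^2$, and also $\hat u\le2u$ by lemma \ref{lem:pure}. If $h=0$, the negative term is absent and $\theta=\theta_o$ will do. To get (\ref{Dbound}) it remains to check that
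\begin{equation*}
\sum_{j'<t\le L}u(t)^2\ge\frac{\ln(\theta_o/2)}{2B^2}\,j\,u(j)^2.
\end{equation*}
In case (ii) the terms with $t\le\theta_oj'$ sum to at least $K^{-2}(\theta_oj)^{2\kappa-1}\ln(\theta_o/2)$. This suffices because $\theta_o^{1-2\kappa}\le2$. In case (i) the sequence $tu(t)^2$ varies slowly and $j/j'$ is bounded, so the sum of these terms is equivalent to $ju(j)^2\ln\theta_o$ when $j$ and $L$ are large. For bounded $j$ the left-hand side diverges with $L$. This proves (\ref{Dbound}).

Define $\hat v(0):=\sigma^2$ and $\hat v(y):=\sigma^2\sum_{t=1}^y\hat u(t)^2\hat v(y-t)$ for $y\ge1$. Summing a geometric series we get
\begin{equation}
\label{Vbound}
\sum_{y=0}^j\hat v(y)\le\frac1{D(j)}\le\frac{\varepsilon}{j\,u(j)^2}\qquad\mbox{for }1\le j\le4RL.
\end{equation}

\textit{Three replicas.} Take $f:=\one_{[1,a]}$ and $g:=\one_{[1,\ell]}$ in (\ref{chaos}). For $1\le t\le\ell$ we have $f^+(t)\le Ca\,u(t+a)$ and $g^-(t)\le C\ell u(\ell)$. Hence, with $t_0:=-a$, the coefficient of $\zeta_{t_1}\cdots\zeta_{t_k}$ is non-negative and at most
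\begin{equation*}
Ce^{\theta\ell/L}\,a\,\ell\,u(\ell)\prod_{i=1}^k\hat u(t_i-t_{i-1}),
\end{equation*}
also when $k=0$. The third moment is a sum over three subsets of $\{1,\ldots,\ell\}$, which we call replicas. A term vanishes unless each occupied site belongs to two or three replicas. As in Ref.\ \cite{CSZmom}, we list the occupied sites in increasing order and group them into runs. A run is either a single site of all three replicas or a maximal string of sites of one and the same pair.

At the end of a run, two replicas have their latest point there and the latest point of the third lies $z$ sites behind. We have $z=0$ after a triple site and at $t_0$. Suppose that the next run starts $d\ge1$ sites later. If it is a pair run spanning a distance $y\ge0$, then the pair must contain the lagging replica when $z>0$. Its total weight is $\hat u(d)\hat u(d+z)\hat v(y)$, and the new lag is $d+y$. If it is a triple site, then its weight is at most $\varepsilon\,\hat u(d)^2\hat u(d+z)$ in absolute value, and the new lag is $0$. All lags are at most $2\ell$. Thus the sum over one run is dominated by the operator
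\begin{equation*}
\mathcal{K}\psi(z):=\sum_{d=1}^{2\ell}\hat u(d)\,\hat u(d+z)\Bigg[3\sum_{y=0}^{2\ell-d}\hat v(y)\,\psi(d+y)+\varepsilon\,\hat u(d)\,\psi(0)\Bigg].
\end{equation*}

Take $\psi(z):=(1+z)^{-1/5}$, and let $C_B$ denote constants that depend only on $B$. We split the inner sum according to $2^kd\le d+y<2^{k+1}d$. By (\ref{Vbound}) and (\ref{potter}), the $k$th part is at most $C_B\,\varepsilon\,2^{-k/10}d^{-6/5}u(d)^{-2}$. Moreover, (\ref{potter}) gives $u(d)^3\le B^3d^{-6/5}$. Hence the square bracket is at most $C_B\,\varepsilon\,d^{-6/5}u(d)^{-2}$, and
\begin{equation}
\label{contract}
\mathcal{K}\psi(z)\le C_B\,\varepsilon\sum_{d\ge1}\Big(\frac d{d+z}\Big)^{9/20}d^{-6/5}\le C_o\,\varepsilon\,\psi(z)\le\frac12\psi(z).
\end{equation}
The first run has $z=0$ and $d>a$, and for it the same computation gives the bound $Ca^{-1/5}$. Since $1\le(1+2\ell)^{1/5}\psi(z)$ for $z\le2\ell$, the total weight of the terms with $k\ge1$ runs is at most $C2^{-k}(\ell/a)^{1/5}$. We sum over $k$ and add 1 for the term with no run. This proves the lemma. When $h=0$, no constant in the final bound depends on $R$.\qed

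\section{Proof of lemma \ref{lem:second}}
\label{app:second}

Let $I\subseteq[0,R]$. The masses of the moment measures are bounded by lemma \ref{lem:third}. Hence for (a) it suffices to treat the means and covariances of the integrals of $f(a)g(b)$ against $\nu_n^I$, with $f$ and $g$ continuous on the closure of $I$. We extend $f$ and $g$ by zero outside $I$ and apply (\ref{chaos}) to $f(\cdot/L)$ and $g(\cdot/L)$.

Put $e_x(t):=t^{\kappa-1}\mathcal{E}(xt)$. By lemma \ref{lem:pure}, $u_h(\lceil tL\rceil)/u(L)$ converges to $e_x(t)$ locally uniformly on $(0,R]$, and it is at most $Ct^{-11/20}$. The terms containing $u_h(0)$ are negligible because $Lu(L)\to+\infty$. Since the limit of $L^2p(L)u(L)$ depends only on $\kappa$, the means converge as claimed. For the same reasons, uniformly in $t\in[0,R]$,
\begin{equation*}
\frac{f^+(\lfloor tL\rfloor)}{Lu(L)}\to\int_0^tf(a)\,e_x(t-a)\,da,\qquad\frac{g^-(\lfloor tL\rfloor)}{Lu(L)}\to\int_t^Rg(b)\,e_x(b-t)\,db.
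\end{equation*}

Define $v(0):=\sigma^2$ and $v(y):=\sigma^2\sum_{t=1}^y\one_{\{t\le RL\}}u_h(t)^2v(y-t)$ for $y\ge1$. By (\ref{chaos}), the covariance of the integrals associated with $(f_1,g_1)$ and $(f_2,g_2)$ is
\begin{equation}
\label{cov}
e^{2h}p(L)^2\sum_{y\ge0}v(y)\sum_tf_1^+(t)f_2^+(t)\,g_1^-(t+y)g_2^-(t+y).
\end{equation}
This is an integral against the measure $G_n:=Lu(L)^2\sum_{y\ge0}v(y)\delta_{y/L}$. The integrand is supported in $[0,R]$ and converges uniformly to a continuous function that depends only on $\kappa$, $x$, and the test functions. So it suffices to show that $G_n$ has a vague limit that depends only on $\kappa$, $x$, $\tau$, and $R$. Whenever the denominator is positive, we have
\begin{equation*}
\int e^{-\theta y}\,G_n(dy)=\frac{Lu(L)^2}{\sigma^{-2}-\sum_{1\le t\le RL}u_h(t)^2e^{-\theta t/L}}.
\end{equation*}
By (\ref{adm}), the reciprocal of the right-hand side converges to
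\begin{equation}
\label{laplace}
\tau+\int_0^\infty\Big[t^{2\kappa-2}e^{-t}-\one_{\{t\le R\}}e_x(t)^2e^{-\theta t}\Big]dt.
\end{equation}
Dominated convergence applies because, by (\ref{potter}) and lemma \ref{lem:pure} with $\kappa'=2/5$, the rescaled summands are bounded in absolute value by $Ct^{-7/10}e^{-t/2}$. As $\kappa\le1/2$, the expression (\ref{laplace}) increases to $+\infty$ with $\theta$. In particular it is positive for all large $\theta$. The continuity theorem for Laplace transforms of measures (see \cite{Feller}, chapter XIII.1, theorem 2a) gives the vague convergence of $G_n$ and proves (a).

The coefficients in (\ref{chaos}) increase with $h$, so for (b) we may suppose that $h=0$, as in (c). Then the restriction $t\le RL$ can be dropped from the definition of $v$. The vague limit $G$ of $G_n$ does not depend on $R$, and for every $\theta>1$
\begin{equation*}
\int e^{-\theta y}\,G(dy)=\bigg[\tau+\int_0^\infty t^{2\kappa-2}\big(e^{-t}-e^{-\theta t}\big)dt\bigg]^{-1}.
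\end{equation*}
Put $\ell:=\lfloor RL\rfloor$. In the formula (\ref{cov}) for the variance of the total mass, keep only the terms with $\ell/10\le t\le\ell/5$ and $y\le7\ell/10$. Each of the four factors in the inner sum is then at least $c\,\ell u(\ell)$. It follows that
\begin{equation*}
\liminf_{n\uparrow\infty}\mathrm{Var}[Y_\ell]\ge c\,\liminf_{n\uparrow\infty}\ \ell u(\ell)^2\sum_{y\le7\ell/10}v(y)\ge c\,R^{2\kappa-1}\,G\big([0,7R/10)\big),
\end{equation*}
with $c$ independent of $R$. Since $G$ is not the zero measure, (b) follows. If $\tau=0$, then the Laplace transform of $G$ diverges as $\theta\downarrow1$. Hence $G([0,y))\ge e^{4y/5}$ for arbitrarily large $y$. As $(4/5)(7/10)>1/2$, this proves (c).\qed

\end{document}
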